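\documentclass[a4paper,12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage[left=2cm,right=2cm]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\XX}{\mathbb{X}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\ind}[1]{\mathbf{1}_{\{#1\}}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Inf}{Inf}

\title[Noise sensitivity on the Poisson space and in sparse graphs]{The Benjamini--Kalai--Schramm theorem for Poisson functionals, general product spaces and sparse random graphs}
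\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend the Benjamini--Kalai--Schramm theorem on noise sensitivity to functionals of an arbitrary Poisson process and to functions of arbitrary independent random variables, for which the classical statement is false. The sum of squared influences is replaced by the least $L_2$ cost of a majorant for the influences of finite configurations. We bound the chaos weights by this quantity, with universal constants and the optimal power of the logarithm. This gives a necessary and sufficient condition for noise sensitivity of increasing functionals.

As applications, we characterize the noise sensitive increasing properties of $G(n,p)$ for all $p\le 1/2$, determine for which $p\ge n^{-3/2}$ the classical criterion remains valid for them, and show that $\log n/\log\log n$ is the critical size in a theorem of Lubetzky and Steif on growing strictly balanced subgraphs.
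\end{abstract}

\maketitle

\section{Introduction}

\subsection*{Motivation and informal description of main results}

A sequence of events is noise sensitive if resampling a small fixed fraction of the input makes the outcome asymptotically independent of the original one. The basic theorem on this notion is due to Benjamini, Kalai and Schramm \cite{BKS}. For unbiased bits, events are noise sensitive whenever the sum of their squared influences tends to zero. For increasing events this condition is also necessary, and it is equivalent to being asymptotically uncorrelated with all weighted majorities. The strength of the theorem is that upper bounds on probabilities, which involve no cancellations, control the Fourier weight of every fixed order.

As observed already in \cite{BKS}, the theorem breaks down when the bits are rarely equal to one. This is the regime of sparse random graphs and, in the limit, of Poisson processes. For instance, containing a triangle is not a noise sensitive property of $G(n,1/n)$, although its first order Fourier weight tends to zero. Excluding events decided by a few edges does not repair the theorem: the event that $G(n,n^{-3/4})$ has more triangles than expected is another counterexample, and no bounded set of edges has a noticeable effect on it. To our knowledge, the problem of finding a criterion of this type valid for every bias, or on the Poisson space, has remained open. We solve it in this article.

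Let $\eta$ be a Poisson process with intensity $\lambda$ and let $F=F(\eta)$ be square integrable. The \emph{influence} of a finite configuration of points $S$ is
\[
\Inf_F(S)=\E|F(\eta+S)-F(\eta)|.
\]
Summing the squares of these numbers would be too wasteful, because an influential point makes every configuration containing it influential. Instead we allow the influence of $S$ to be charged to its parts, and set
\[
\II_d(F)=\inf\Big\{\sum_{j=1}^d\frac1{j!}\int\beta^2\,d\lambda^{\otimes j}\colon\ \beta\ge0,\ \ \Inf_F(S)\le\sum_{\emptyset\ne U\subseteq S}\beta(U)\text{ for }|S|\le d\Big\}.
\]
For unbiased bits everything can be charged to single points, and $\II_d$ is comparable to the sum of squared influences.

Our main estimate, Theorem \ref{thm:level}, says that the variance $W_d(F)$ of the $d$-th chaos component of $F$ satisfies
\begin{equation}\label{eq:intro}
W_d(F)\le C^d\,\II_d(F)\Big(1+\frac1d\log_+\frac{\Var F}{\II_d(F)}\Big)^{d-1},
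\end{equation}
where $C$ is universal. No further assumption on $F$ or $\lambda$ is needed. In Theorem \ref{thm:BKS} we deduce that increasing events are noise sensitive if and only if $\II_d\to0$ for every $d$. The role of weighted majorities is taken over by level sets of Poisson $U$-statistics with nonnegative kernels. The influence criterion carries over to arbitrary independent random variables (Corollary \ref{cor:product}).

For graph properties the infimum can be evaluated. Let $b(H)$ be the increase in probability caused by planting a copy of a graph $H$. We show that an increasing property of $G(n,p)$, $p\le1/2$, is noise sensitive if and only if
\[
b(H)^2\min_{J\subseteq H,\ e_J\ge1}n^{v_J}p^{e_J}\to0\qquad\text{for every fixed graph }H.
\]
If $p=n^{-o(1)}$ it suffices to test a single edge, and if $p=c/n$ it suffices to test an edge and the cycles.

\subsection*{Connections with previous results}

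For unbiased bits, \eqref{eq:intro} is due to Talagrand \cite{Ta} for $d=2$, to Benjamini, Kalai and Schramm \cite{BKS} for fixed $d$, and to Keller and Kindler \cite{KK} with good dependence on $d$. Biased bits are treated in \cite{KK,ABGM}, with constants which necessarily degenerate as $p\to0$. The recent extensions \cite{CD,AHT} rely on hypercontractivity. On the Poisson space hypercontractivity fails, and it survives only for special classes of functionals \cite{NPY}. Noise sensitivity has been established there by comparison with discrete models \cite{ABGM} or through exploration algorithms \cite{LPY}; see also \cite{BO} for the related notion of superconcentration. Particular properties of sparse random graphs were analysed in \cite{LS,LuP}.

Two neighbouring theories are already uniform in the bias. The first describes functions of bounded total influence. It goes back to Friedgut and Bourgain \cite{Fr} and Hatami \cite{Ha}, and it recently led to a proof of Friedgut's conjecture by Liu and Meng \cite{LM}, sharpened in \cite{FM}. It accounts for the first triangle example above but not for the second. The other is global hypercontractivity, due to Keevash, Lifshitz, Long and Minzer \cite{KLLM} and refined by Keller, Lifshitz and Marcus \cite{KLM}. It yields noise sensitivity of events of vanishing probability which remain unlikely after fixing boundedly many coordinates. Our criterion also covers events of constant probability and requires no such hypothesis.

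Our starting point is the work of Adamczak and Kutek \cite{AK}. By cutting the space into small cells they transferred moment inequalities from independent variables to multiple Poisson integrals. In particular \cite[Corollary 2.7]{AK} gives, for $q\ge2$,
\begin{equation}\label{eq:AK}
\|I^{(m)}(g)\|_q\le C_m\sum_{j=0}^m q^{(m+j)/2}B_j,
\end{equation}
where $B_j$ is the essential supremum of the $L_2$ norm of $g$ with $j$ arguments frozen. To prove a law of the iterated logarithm, they applied \eqref{eq:AK} to kernels truncated so that all the $B_j$ are under control. We use this scheme in place of hypercontractivity. After a truncation dictated by the majorant $\beta$, an induction bounds $B_j$ by a multiple of $q^{(m-j)/2}$, so that all terms of \eqref{eq:AK} have the same order. Used as it stands, \eqref{eq:AK} leads to \eqref{eq:intro} with an unspecified constant $C_d$. To get $C^d$ we combine the discretization of \cite{AK} with the replacement argument of \cite{KLLM,KLM}. Bounding conditional norms by induction is also an idea used in \cite{KLM}, for global functions. The new ingredients are the functional $\II_d$ and the truncation, which removes the globalness assumption and makes the local estimates summable.

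\subsection*{Organization of the article}
Section \ref{sec:main} contains the notation and the general results, and Section \ref{sec:appl} their consequences for random graphs. The respective proofs are in Sections \ref{sec:proofs} and \ref{sec:proofs-appl}. The appendices contain an inequality for polynomials in independent variables and the passage from Poisson processes to product spaces.

\section{Main results}\label{sec:main}

\subsection{Notation and setting}

Let $(\XX,\mathcal X,\lambda)$ be a $\sigma$-finite measure space with $\mathcal X$ countably generated, and let $\eta$ be a proper Poisson process with intensity $\lambda$. The facts recalled below can be found in \cite{LP11} and \cite[Chapters 18 and 20]{LP}.

\subsection*{Configurations and chaos expansion}
A \emph{configuration} is a finite sequence $S=(x_1,\ldots,x_d)$ of points of $\XX$, repetitions being allowed. We write $|S|=d$ and identify $S$ with $\sum_i\delta_{x_i}$. The notation $U\subseteq S$ refers to the $2^{|S|}$ subsequences of $S$. All functions and sets of configurations are measurable and symmetric. We equip configurations with the measure $\Lambda=\sum_{d\ge0}\lambda^{\otimes d}/d!$, which gives mass one to $\emptyset$. For $\varphi\ge0$ it satisfies
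\begin{equation}\label{eq:split}
\int\sum_{U\subseteq S}\varphi(U,S-U)\,\Lambda(dS)=\iint\varphi(U,R)\,\Lambda(dU)\Lambda(dR).
\end{equation}

For square integrable $F=F(\eta)$ put
\[
D_SF=\sum_{T\subseteq S}(-1)^{|S|-|T|}F(\eta+T),\qquad \widehat F(S)=\E D_SF,\qquad W_d(F)=\int_{|S|=d}\widehat F^2\,d\Lambda .
\]
Then $\E FG=\int\widehat F\widehat G\,d\Lambda$, so $\Var F=\sum_{d\ge1}W_d(F)$. Let $I^{(m)}(g)$ be the Wiener--It\^o integral of a symmetric $g\in L_2(\lambda^{\otimes m})$. For $G=I^{(m)}(g)/m!$ we have $\widehat G=g$ on $\{|S|=m\}$ and $\widehat G=0$ elsewhere. Moreover,
\begin{equation}\label{eq:energy}
\E\int_\XX(D_xF)^2\lambda(dx)=\sum_{d\ge1}dW_d(F),
\end{equation}
where both sides may be infinite. We call $F$ \emph{increasing} if adding a point never decreases it.

\subsection*{Noise}
For $\varepsilon\in(0,1)$ let $\eta^\varepsilon$ be obtained by deleting each point of $\eta$ independently with probability $\varepsilon$ and adding an independent Poisson process of intensity $\varepsilon\lambda$. Then
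\begin{equation}\label{eq:noise}
\Cov(F(\eta),F(\eta^\varepsilon))=\sum_{d\ge1}(1-\varepsilon)^dW_d(F).
\end{equation}
Functionals $F_n$ with bounded variances, possibly defined over different spaces, are \emph{noise sensitive} if this covariance tends to zero for every $\varepsilon$. Equivalently, $W_d(F_n)\to0$ for every $d\ge1$.

Independent bits with mean $p\le1/2$ are a special case. Take $\XX$ finite with $\lambda(\{i\})=-\log(1-p)\in[p,2p]$, and let the $i$-th bit be $\ind{\eta(\{i\})>0}$. Passing to $\eta^\varepsilon$ has the same effect in law as resampling each bit with probability $(1-(1-p)^\varepsilon)/p\in[\varepsilon,2\varepsilon]$. Hence the definition above agrees with the usual one.

\subsection{Inequalities for chaos weights}

Recall that $\Inf_F(S)=\E|F(\eta+S)-F(\eta)|$.

\begin{defi}
A \emph{$d$-majorant} of $F$ is a nonnegative function $\beta$ on $\{1\le|U|\le d\}$ such that
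\[
\Inf_F(S)\le\sum_{\emptyset\ne U\subseteq S}\beta(U)\qquad\text{for $\Lambda$-almost all $S$ with }|S|\le d.
\]
We let $\II_d(F)$ be the infimum of $\int\beta^2d\Lambda$ over all $d$-majorants.
\end{defi}

Thus $\II_1(F)=\int(\E|D_xF|)^2\lambda(dx)$ is the sum of squared influences of single points.

\begin{theorem}\label{thm:level}
Let $0<\Var F<\infty$, $d\ge1$ and $\II_d(F)<\infty$. For every even integer $q\ge4$,
\begin{equation}\label{eq:level-q}
W_d(F)\le 2^{8d}q^{d-1}\,\II_d(F)^{1-2/q}(\Var F)^{2/q}.
\end{equation}
Consequently \eqref{eq:intro} holds with a universal constant $C$, its right-hand side being zero if $\II_d(F)=0$.
\end{theorem}

\begin{remark}
Inequality \eqref{eq:intro} is optimal up to the value of $C$. Let $F=\ind{\eta(A)>0}$ with $\lambda(A)=t\ge d$. Then $\II_d(F)=te^{-2t}$ and $\log(\Var F/\II_d(F))\le t$, while $W_d(F)=t^de^{-2t}/d!\ge\II_d(F)(t/d)^{d-1}$.
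\end{remark}

Since the constants are exponential in $d$, the estimates can be summed over all orders.

\begin{cor}\label{cor:noise}
Let $0<\Var F<\infty$, $r\ge1$ and $\II^{(r)}(F)=\sup_{d\ge1}r^{-d}\II_d(F)$. For all $\varepsilon\in(0,1)$,
\begin{equation}\label{eq:KK}
\Cov(F(\eta),F(\eta^\varepsilon))\le\Var F\cdot\Big(\frac{\II^{(r)}(F)}{\Var F}\Big)^{\varepsilon/\log(2^{22}r)}.
\end{equation}
Moreover,
\begin{equation}\label{eq:KKL}
\Var F\cdot\log\frac{\Var F}{\II^{(r)}(F)}\le\log(2^{22}r)\;\E\int_\XX(D_xF)^2\lambda(dx).
\end{equation}
\end{cor}

\begin{remark}
Let $f$ be a Boolean function of bits with mean $p\le1/2$, and let $\iota_i$ be the probability that the $i$-th bit is pivotal. Adding points one at a time gives $\Inf_f(S)\le p^{1-|S|}\sum_{i\in S}\iota_i$. Hence $\II^{(r)}(f)\le p\sum_i\iota_i^2$ for $r=p^{-2}$. So \eqref{eq:KK} contains the theorem of \cite{BKS} and, up to a constant factor in the exponent, its quantitative form from \cite{KK}. Single points also suffice for increasing $F$ with $D_xD_yF\le0$, the class studied in \cite{NPY}, since then $\II_d(F)=\II_1(F)$.
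\end{remark}

\subsection{Criteria for noise sensitivity}

Let $\cU_d$ be the set of nonconstant sums of Poisson $U$-statistics $P=\sum_{S\subseteq\eta}c(S)$, where $c$ is \emph{nonnegative}, bounded, and vanishes unless $1\le|S|\le d$ and $S$ lies in some fixed set of finite measure. For increasing functionals $\II_d$ has the following dual description.

\begin{prop}\label{prop:dual}
If $F$ is increasing, square integrable and nonconstant, then
\[
\II_d(F)=\sup_{P\in\cU_d}\frac{\Cov(F,P)^2}{\Var P}\le W_1(F)+\cdots+W_d(F).
\]
\end{prop}

In particular, for increasing $F$ and $r=1/(1-\varepsilon)$ the left-hand side of \eqref{eq:KK} is at least $\II^{(r)}(F)$. Thus the influences determine the correlation under noise up to a power depending only on $\varepsilon$. In qualitative form we obtain the following theorem.

\begin{theorem}\label{thm:BKS}
Let $F_n$ be increasing Poisson functionals with values in $[0,1]$. The following conditions are equivalent.
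\begin{itemize}
\item[(i)] The sequence $F_n$ is noise sensitive.
\item[(ii)] $\II_d(F_n)\to0$ for every $d$.
\item[(iii)] $\sup_{P\in\cU_d}\sup_{t\in\R}|\Cov(F_n,\ind{P>t})|\to0$ for every $d$.
\end{itemize}
The implication {\rm(ii)}$\Rightarrow${\rm(i)} holds for all functionals with bounded variances, increasing or not.
\end{theorem}

\begin{remark}
No finite set of values of $d$ suffices. Take $N$ groups of $d\ge2$ bits with mean $p=N^{-1/d}$, and let $F$ indicate that some group consists of ones only. Put $\beta(U)=p^{d-|U|}$ for nonempty proper subsets $U$ of a group, and $\beta=0$ otherwise. This shows that $\II_{d-1}(F)=O(p)$ as $N\to\infty$, whereas $W_d(F)$ stays bounded away from zero.
\end{remark}

Consider now independent random variables $X_1,\ldots,X_n$ with values in arbitrary spaces, and a square integrable $f(X)$ with Hoeffding decomposition $\sum_{U\subseteq[n]}f_U(X_U)$. Put $W_d(f)=\sum_{|U|=d}\E f_U^2$. Formula \eqref{eq:noise} then holds for the noise which resamples each variable with probability $\varepsilon$. Let $\II_d(f)$ be the infimum of $\sum_{1\le|U|\le d}\E\beta_U(X_U)^2$ over nonnegative functions $\beta_U$ such that
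\begin{equation}\label{eq:product-majorant}
\E|f(y_S,X_{S^c})-f(X)|\le\sum_{\emptyset\ne U\subseteq S}\beta_U(y_U)
\end{equation}
for all $S\subseteq[n]$ with $|S|\le d$ and almost all $y_S$ with respect to the law of $X_S$.

\begin{cor}\label{cor:product}
In this setting \eqref{eq:level-q} holds with $2^{9d}$ in place of $2^{8d}$, \eqref{eq:intro} holds with a universal constant, and \eqref{eq:KK} holds with $2^{24}$ in place of $2^{22}$. If the $X_i$ are real and $f$ is nondecreasing in each variable, then $\II_d(f)\le2^{d+2}\sum_{j=1}^dW_j(f)$. Hence nondecreasing functions $f_n$ with bounded variances are noise sensitive if and only if $\II_d(f_n)\to0$ for every $d$, whatever the laws of the variables.
\end{cor}

\section{Applications}\label{sec:appl}

\subsection{Increasing graph properties}

Let $G\sim G(n,p)$ with $p=p_n\in(0,1/2]$, and let $\PP_n$ be increasing properties of graphs on $[n]$, invariant under isomorphism. The letters $H,J$ denote graphs with at least one edge and no isolated vertices. Set
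\[
\mu_H=n^{v_H}p^{e_H},\qquad\Phi_H=\min_{J\subseteq H}\mu_J,\qquad b(H)=\p(G\cup H\in\PP_n)-\p(G\in\PP_n),
\]
where in the last expression $H$ is placed anywhere in $K_n$. The first order Fourier weight of $\PP_n$ is of order $n^2p\,b(K_2)^2$, so the classical condition reads
\begin{equation}\label{eq:classical}
n^2p\,b(K_2)^2\to0.
\end{equation}

Call $(p_n)$ \emph{regular} if $n^ip_n^j$ converges in $[0,\infty]$ for all integers $i,j$. Every sequence has a regular subsequence. For regular $(p_n)$, call $H$ \emph{primitive} if $\lim\mu_H>0$ and $\mu_H=o(\mu_J)$ for all $J\subsetneq H$.

\begin{theorem}\label{thm:graphs}
The properties $\PP_n$ are noise sensitive if and only if $\Phi_Hb(H)^2\to0$ for every fixed graph $H$. If $(p_n)$ is regular, it suffices to check this for primitive $H$.
\end{theorem}

\begin{cor}\label{cor:graphs}
{\rm(i)} Let $n^{-3/2}\le p\le1/2$. Condition \eqref{eq:classical} is equivalent to noise sensitivity for all sequences of increasing graph properties if and only if $\log(1/p)=o(\log n)$.

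\noindent{\rm(ii)} Let $p=c/n$ with fixed $c>0$. The properties $\PP_n$ are noise sensitive if and only if
\[
\frac{d}{dc}\,\p\big(G(n,c/n)\in\PP_n\big)=o(\sqrt n)\qquad\text{and}\qquad b(C_k)\to0\ \text{ for every cycle }C_k.
\]
\end{cor}

For comparison, when $p\to0$ the bound of \cite{KK} gives noise sensitivity only if the left-hand side of \eqref{eq:classical} decays faster than every power of $p$. Part (i) requires no rate at all.

\subsection{Growing strictly balanced subgraphs}

A graph is \emph{strictly balanced} if its ratio of edges to vertices exceeds that of every proper subgraph. Let $\Gamma_n$ be strictly balanced graphs with $\ell_n\to\infty$ edges. Lubetzky and Steif \cite{LS} proved that containing $\Gamma_n$ is noise sensitive, even in a stronger sense which we do not address, if $\ell_n\le(\log n/\log\log n)^{1/2}$. They also showed that noise sensitivity may fail for $\ell_n$ of order $\log n$. The next result closes this gap, improving both bounds.

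\begin{prop}\label{prop:LS}
{\rm(i)} If $\ell_n\to\infty$ and $\ell_n=o(\log n/\log\log n)$, then containing $\Gamma_n$ is a noise sensitive property of $G(n,p)$ for every sequence $p\le1/2$.

\noindent{\rm(ii)} There are strictly balanced graphs $\Gamma_n$ with $\ell_n=\Theta(\log n/\log\log n)$ and a sequence $p$ for which this property is not noise sensitive.
\end{prop}

\section{Proofs of main results}\label{sec:proofs}

\subsection{Preliminaries}

We will work with the smoothed functional $Y=\E[F(\eta^{1/2})\mid\eta]$. The following lemma lists its properties.

\begin{lemma}\label{le:smooth}
We have $\widehat Y(S)=2^{-|S|}\widehat F(S)$. For almost every $V\neq\emptyset$ the variable $D_VY$ is square integrable, has kernels $R\mapsto\widehat Y(V+R)$, and satisfies
\begin{equation}\label{eq:L1}
\|D_VY\|_1\le\max_{T\subseteq V}\Inf_F(T).
\end{equation}
Moreover,
\begin{equation}\label{eq:L2}
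\int_{V\ne\emptyset}\|D_VY\|_2^2\,\Lambda(dV)\le\Var F.
\end{equation}
\end{lemma}

\begin{proof}
Mehler's formula \cite[Chapter 20]{LP} states that $D_VY=2^{-|V|}\E[(D_VF)(\eta^{1/2})\mid\eta]$ for almost all $V$. Taking expectations gives the formula for $\widehat Y$. For $V\ne\emptyset$ the signs in the definition of $D_VF$ sum to zero, so we may subtract $F(\eta)$ from each of its $2^{|V|}$ terms. This gives \eqref{eq:L1}.

The weights $W_d(Y)$ decay exponentially, so iterating \eqref{eq:energy} shows that $D_VY\in L_2$ for almost all $V$. The form of its kernels follows from $D_RD_V=D_{V+R}$. By \eqref{eq:split}, the left-hand side of \eqref{eq:L2} equals $\sum_{d\ge1}(2^d-1)4^{-d}W_d(F)$.
\end{proof}

\subsection{A moment inequality with conditional norms}

The next proposition is a version of \eqref{eq:AK} with explicit constants. The transfer to the Poisson space follows \cite{AK}.

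\begin{prop}\label{prop:moment}
Let $g\in L_2(\lambda^{\otimes m})$ be symmetric and let $Z=I^{(m)}(g)/m!$. For $|U|\le m$ put $B(U)=(\int_{|R|=m-|U|}g(U+R)^2\Lambda(dR))^{1/2}$. Then for every even $q\ge2$,
\begin{equation}\label{eq:moment}
\E Z^q\le(4q)^{qm/2}\int_{|U|\le m}q^{q|U|/2}B(U)^q\,\Lambda(dU).
\end{equation}
\end{prop}

\begin{proof}
Attaching independent uniform marks to the points changes neither side, so we may assume that $\lambda$ is non-atomic (see \cite[Appendix C]{AK}). All cumulants of order at least two of a centered Poisson variable $\xi$ with parameter $s$ equal $s$. Hence there is $s_0=s_0(q)>0$ such that $|\E\xi^k|\le2s$ for $2\le k\le q$ and $s\le s_0$.

Let $A_1,\ldots,A_N$ be disjoint cells of measures $s_i\in(0,s_0]$. Suppose first that $g$ is constant on each product of $m$ distinct cells and vanishes elsewhere. Then
\[
Z=\sum_{S\subseteq[N],\,|S|=m}c_S\prod_{i\in S}(\eta(A_i)-s_i),
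\]
where the $c_S$ are the values of $g$, and \eqref{eq:moment} is exactly Lemma \ref{le:poly}.

Step functions of this form are dense among symmetric square integrable functions. This holds by \cite[Lemma 4.1]{AK} and because cells can be subdivided. Thus a general $g$ is the $L_2$ limit of its orthogonal projections $g_k$ onto the step functions associated with suitable systems of cells. Each $g_k$ arises from $g$ by restricting it to a product set, averaging over cells in every variable, and replacing some values by zero. None of these operations increases the norm in $L_q(\lambda^{\otimes j};L_2(\lambda^{\otimes(m-j)}))$. So the right-hand side of \eqref{eq:moment} for $g_k$ is at most that for $g$. The integrals of $g_k$ converge in $L_2$, and Fatou's lemma along an almost surely convergent subsequence finishes the proof.
\end{proof}

\subsection{Estimates for truncated kernels}

Fix $d\ge1$ and an even $q\ge4$, and write $q'=q/(q-1)$. In the next lemma nothing is assumed about the configurations which are not contained in a member of $\cA$.

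\begin{lemma}\label{le:trunc}
Let $b>0$, and let $\cA$ be a set of configurations of size $d$ such that $\|D_VY\|_{q'}\le b$ whenever $\emptyset\ne V\subseteq S\in\cA$. Define
\[
M(V)=\Big(\int\widehat Y(V+R)^2\,\ind{V+R\in\cA}\,\Lambda(dR)\Big)^{1/2}.
\]
Then $M(V)\le b\,(6q)^{(d-|V|)/2}$ for almost all $V$ with $1\le|V|\le d$.
\end{lemma}

\begin{proof}
We use induction on $m=d-|V|$. If $m=0$, then $M(V)=|\E D_VY|\ind{V\in\cA}\le b$.

Let $m\ge1$. By Fubini's theorem and the induction hypothesis, almost every $V$ of size $d-m$ has the following properties: the conclusions of Lemma \ref{le:smooth} hold, $M(V)<\infty$, and $M(V+U)\le b(6q)^{(m-|U|)/2}$ for almost all $U$ with $1\le|U|\le m$. Fix such a $V$ and suppose that $M:=M(V)>b(6q)^{m/2}$. Since $M>0$, $V$ is contained in a member of $\cA$, and so $\|D_VY\|_{q'}\le b$.

We apply Proposition \ref{prop:moment} to $g(R)=\widehat Y(V+R)\ind{V+R\in\cA}$, for which $B(U)=M(V+U)$. For $0\le j\le m$ we have $B\le M(6q)^{-j/2}$ almost everywhere on $\{|U|=j\}$, and \eqref{eq:split} gives $\int_{|U|=j}B^2d\Lambda=\binom mjM^2$. Therefore
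\[
\int_{|U|=j}q^{qj/2}B^q\,d\Lambda\le\binom mj\big(q\,6^{-(q-2)/2}\big)^jM^q\le\binom mjM^q.
\]
Summing over $j$ we get $\|Z\|_q\le(4q)^{m/2}2^{m/q}M\le(6q)^{m/2}M$. By H\"older's inequality,
\[
M^2=\E[Z\,D_VY]\le b\,(6q)^{m/2}M,
\]
which contradicts the assumption on $M$.
\end{proof}

\subsection{Proof of the inequalities for chaos weights}

\begin{proof}[Proof of Theorem \ref{thm:level}]
Let $K>\II_d(F)$ and choose a $d$-majorant $\beta$ with $\int\beta^2d\Lambda\le K$. We first enlarge $\beta$ so that it also controls second moments. Put $\kappa=(K/\Var F)^{1/2}$ and
\[
\gamma(U)=\beta(U)+\kappa\|D_UY\|_2,\qquad1\le|U|\le d.
\]
By \eqref{eq:L2}, $\int\gamma^2d\Lambda\le4K$. For $|S|=d$ let $\gamma^*(S)=\max_{\emptyset\ne U\subseteq S}\gamma(U)$.

For almost every $S$ of size $d$ the number $\gamma^*(S)$ is finite and, by \eqref{eq:L1}, all nonempty $V\subseteq S$ satisfy
\[
\|D_VY\|_1\le2^d\gamma^*(S),\qquad\|D_VY\|_2\le\gamma^*(S)/\kappa.
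\]
We discard the exceptional null set. Since $\|\cdot\|_{q'}\le\|\cdot\|_1^{1-2/q}\|\cdot\|_2^{2/q}$, we obtain
\[
\|D_VY\|_{q'}\le2^d\kappa^{-2/q}\gamma^*(S).
\]
Hence for each integer $k$, Lemma \ref{le:trunc} applies to $\cA_k=\{S\colon|S|=d,\ \gamma^*(S)\le2^k\}$ with $b=2^{d+k}\kappa^{-2/q}$. Let $M_k$ be the corresponding function $M$, and let $E_k=\{U\colon2^{k-1}<\gamma(U)\le2^k\}$.

If $\gamma^*(S)=0$ then $\widehat Y(S)=0$. Otherwise there is $k$ such that $S\in\cA_k$ and $S$ contains a member of $E_k$. Using \eqref{eq:split}, and then Lemma \ref{le:trunc} with $|U|\ge1$, we get
\begin{align*}
W_d(Y)&\le\sum_k\int_{\cA_k}\widehat Y(S)^2\sum_{U\subseteq S}\ind{U\in E_k}\,\Lambda(dS)=\sum_k\int_{E_k}M_k^2\,d\Lambda\\
&\le4^d\kappa^{-4/q}(6q)^{d-1}\sum_k4^k\Lambda(E_k)\le4^d\kappa^{-4/q}(6q)^{d-1}\cdot16K.
\end{align*}
Now $W_d(F)=4^dW_d(Y)$ and $16^{d+1}6^{d-1}\le2^{8d}$. Letting $K\downarrow\II_d(F)$ proves \eqref{eq:level-q}.

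If $\II_d(F)>0$, let $L=\log_+(\Var F/\II_d(F))$ and take an even $q\in[4+L/d,\,6+L/d]$. Then $(\Var F/\II_d(F))^{2/q}\le e^{2d}$, and \eqref{eq:intro} follows with $C=6\cdot2^8e^2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:noise}]
We may assume that $\Var F=1$ and $\II^{(r)}(F)<\infty$. The numbers $W_d=W_d(F)$ then form a probability distribution on the positive integers. By \eqref{eq:level-q} with $q=4$, $W_d\le2^{10d}r^{d/2}\II^{(r)}(F)^{1/2}$. For $\rho=2^{-11}r^{-1/2}$ this gives
\[
\sum_{d\ge1}\rho^dW_d\le\II^{(r)}(F)^{1/2}.
\]
Let $\theta=\varepsilon/\log(1/\rho)\le1$. Then $1-\varepsilon\le\rho^\theta$, so Jensen's inequality yields $\sum(1-\varepsilon)^dW_d\le(\sum\rho^dW_d)^\theta$. This proves \eqref{eq:KK}. Jensen's inequality also gives $\rho^{\sum dW_d}\le\sum\rho^dW_d$, which together with \eqref{eq:energy} proves \eqref{eq:KKL}.
\end{proof}

\subsection{Proof of the criteria for noise sensitivity}

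\begin{proof}[Proof of Proposition \ref{prop:dual}]
We work in the Hilbert space $L_2(\{1\le|U|\le d\},\Lambda)$. Since $F$ is increasing,
\begin{equation}\label{eq:mobius}
\Inf_F(S)=\E F(\eta+S)-\E F(\eta)=\sum_{\emptyset\ne U\subseteq S}\widehat F(U).
\end{equation}
If $P\in\cU_d$ has kernel $c$, then $\widehat P(U)=\int c(U+R)\Lambda(dR)$, see \cite{RS}. Thus $\Var P=\|\widehat P\|^2$ and $\Cov(F,P)=\langle\widehat F,\widehat P\rangle$. By \eqref{eq:split}, every $\beta$ in our space satisfies
\[
\langle\beta,\widehat P\rangle=\int c(S)\sum_{\emptyset\ne U\subseteq S}\beta(U)\,\Lambda(dS).
\]
Together with \eqref{eq:mobius} this shows that $\Cov(F,P)\ge0$, and that a nonnegative $\beta$ is a $d$-majorant if and only if $\langle\beta-\widehat F,\widehat P\rangle\ge0$ for all $P\in\cU_d$. In particular each $d$-majorant has norm at least $\sup_P\langle\widehat F,\widehat P\rangle/\|\widehat P\|$.

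Conversely, let $\beta_0$ be the metric projection of $\widehat F$ onto the closed convex cone generated by $\{\widehat P\colon P\in\cU_d\}$. It is nonnegative, it satisfies $\langle\beta_0-\widehat F,\widehat P\rangle\ge0$ for all $P$, and its norm equals the above supremum. Finally, $\|\beta_0\|^2\le\|\widehat F\|^2=\sum_{j=1}^dW_j(F)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:BKS}]
Theorem \ref{thm:level} gives (ii)$\Rightarrow$(i), without monotonicity.

(iii)$\Rightarrow$(ii). Let $\delta_n$ be the supremum in (iii), and let $P\in\cU_d$ have variance one. By Chebyshev's inequality,
\[
\Cov(F_n,P)=\int_\R\Cov(F_n,\ind{P>t})\,dt\le\int_\R\min\big(\delta_n,(t-\E P)^{-2}\big)\,dt=4\sqrt{\delta_n}.
\]
It remains to use Proposition \ref{prop:dual}.

(i)$\Rightarrow$(iii). We use a reduction due to Peres \cite{Pe} and the following result of \cite{DRST,HKM}. For fixed $d$ there are numbers $\delta(m)\to0$ such that, for every polynomial $Q$ of degree at most $d$, flipping a uniformly chosen coordinate of a uniform $z\in\{0,1\}^m$ changes $\ind{Q(z)>0}$ with probability at most $\delta(m)$.

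Let $h=\ind{P>t}$ with $P\in\cU_d$. Take independent Poisson processes $\eta_j,\eta_j'$, $j\le m$, of intensity $\lambda/m$, and set $\eta(z)=\sum_j(z_j\eta_j+(1-z_j)\eta_j')$. Given these processes, $P(\eta(z))$ is a polynomial of degree at most $d$ in $z$. Flipping one coordinate of $z$ produces a pair distributed as $(\eta,\eta^{1/m})$. By \eqref{eq:noise},
\[
\sum_{k>m}W_k(h)\le2\sum_{k\ge1}\big(1-(1-1/m)^k\big)W_k(h)=\p\big(h(\eta)\ne h(\eta^{1/m})\big)\le\delta(m).
\]
Hence $|\Cov(F_n,h)|\le(\sum_{k=1}^mW_k(F_n))^{1/2}+\delta(m)^{1/2}$, uniformly in $P$ and $t$. We let $n\to\infty$ and then $m\to\infty$.
\end{proof}

Corollary \ref{cor:product} is proved in Appendix \ref{app:product}.

\section{Proofs of results from Section \ref{sec:appl}}\label{sec:proofs-appl}

In this section the constants implicit in $\lesssim$ and $\asymp$ do not depend on $n$. We realize $G$ as the support of a Poisson process on the edges of $K_n$, and let $F=\ind{G\in\PP_n}$. For every nonempty configuration $S$, $\Inf_F(S)$ is the value of $b$ on the support of $S$. The copies of a fixed graph $J$, regarded as configurations without repetitions, have $\Lambda$-measure $\asymp\mu_J$, and $\widehat F$ takes a single value $\widehat F(J)$ on them. Together with \eqref{eq:mobius} this gives
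\begin{equation}\label{eq:graph}
\mu_J\widehat F(J)^2\lesssim W_{e_J}(F),\qquad\Phi_H^{1/2}b(H)\le\sum_{J\subseteq H}\Phi_H^{1/2}|\widehat F(J)|\lesssim\sum_{j=1}^{e_H}W_j(F)^{1/2}.
\end{equation}

\subsection{Proofs for increasing graph properties}

\begin{proof}[Proof of Theorem \ref{thm:graphs}]
Necessity follows from \eqref{eq:graph}. For sufficiency, consider the finitely many isomorphism types $H$ with $e_H\le d$, and for each choose $J_H\subseteq H$ with $\mu_{J_H}=\Phi_H$. Then $\beta(U)=\sum_Hb(H)\ind{U\text{ is a copy of }J_H}$ is a $d$-majorant. Hence
\begin{equation}\label{eq:graph-I}
\II_d(F)\lesssim\max_{e_H\le d}\Phi_Hb(H)^2,
\end{equation}
and Theorem \ref{thm:level} applies.

Now let $(p_n)$ be regular and assume the condition only for primitive graphs. We prove by induction that $W_d(F)\to0$. Suppose this holds for all smaller orders. By \eqref{eq:graph}, $\Phi_Jb(J)^2\to0$ whenever $e_J<d$. In view of \eqref{eq:graph-I} and Theorem \ref{thm:level}, it remains to treat non-primitive $H$ with $d$ edges. For these, by \eqref{eq:graph} again, it is enough to show that $\Phi_H\widehat F(H)^2\to0$.

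This is clear if $\Phi_H\to0$ or $\Phi_H=o(\mu_H)$, since both $\widehat F(H)$ and $\mu_H\widehat F(H)^2$ are bounded. Otherwise, by regularity, $\mu_H\asymp\Phi_H\gtrsim1$. As $H$ is not primitive, there is $J\subsetneq H$ with $\mu_J\lesssim\mu_H$, and then $\Phi_J\asymp\mu_J\asymp\mu_H$.

Fix a copy of $J$ and apply Proposition \ref{prop:moment} with $q=4$ and $m=d-e_J$ to $g(R)=\ind{J+R\text{ is a copy of }H}$. We have $B(\emptyset)^2\asymp\mu_H/\mu_J\asymp1$. If $B(U)\ne0$, then $J+U$ is a copy of a subgraph of $H$, and $B(U)^2\lesssim\mu_H/\mu_{J+U}\lesssim1$. Hence $\int B^4d\Lambda\lesssim\int B^2d\Lambda=2^mB(\emptyset)^2$, and so $\|Z\|_4\lesssim1$.

By \eqref{eq:L1}, $\|D_JY\|_1\le b(J)$. By \eqref{eq:L2} and symmetry, $\|D_JY\|_2^2\lesssim1/\mu_J$. Therefore
\[
2^{-d}|\widehat F(H)|B(\emptyset)^2=|\E[Z\,D_JY]|\lesssim\|D_JY\|_{4/3}\lesssim b(J)^{1/2}\mu_J^{-1/4}.
\]
It follows that $\Phi_H\widehat F(H)^2\lesssim\Phi_J^{1/2}b(J)\to0$.
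\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:graphs}]
We begin with (ii), where $\mu_H\asymp n^{v_H-e_H}$. A primitive $H\ne K_2$ satisfies $0\le v_H-e_H<1$. So it contains a cycle $J$ with $\mu_J\asymp\mu_H$, and must equal this cycle. For cycles $\Phi_H\asymp1$. By the Margulis--Russo formula, the derivative in (ii) is of order $n\,b(K_2)$. Thus (ii) follows from Theorem \ref{thm:graphs}.

If $p=n^{-o(1)}$, then along any regular subsequence the only primitive graph is $K_2$. This proves one direction of (i).

For the other direction, pass to a regular subsequence with $p\le n^{-\alpha}$ for some $\alpha>0$; for the remaining $n$ we take trivial properties. We first find a graph $H_0$ with $1\lesssim\Phi_{H_0}=o(n^2p)$. If $np\to0$, take the path with two edges. Otherwise take $K_k$, where $k\ge3$ is the largest integer with $\lim np^{(k-1)/2}>0$. Then $\Phi_{K_k}\gtrsim1$ and $\mu_{K_k}/(n^2p)=(np^{(k+1)/2})^{k-2}\to0$. Along a further subsequence, a fixed $H\subseteq H_0$ satisfies $1\lesssim\mu_H=\Phi_H=o(n^2p)$.

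Let $X$ be the number of copies of $H$ in $G$. The standard estimate $\Var X\lesssim\mu_H^2/\Phi_H$ \cite[Lemma 3.5]{JLR} gives a set $\mathcal T$ of $O(\sqrt{\mu_H})$ integers with $\p(X\in\mathcal T)\ge3/4$. Write $b_t$ for the function $b$ of the property $\{X>t\}$. Planting a copy of $H$ increases $X$ unless this copy is already present, so $\sum_{t\in\mathcal T}b_t(H)\ge1/4$. Planting an edge increases $\E X$ by $O(\mu_H/(n^2p))$, so $\sum_{t\in\mathcal T}b_t(K_2)\lesssim\mu_H/(n^2p)$. Hence, for a small constant $c>0$, some $t\in\mathcal T$ satisfies
\[
b_t(H)\ge c\,\frac{n^2p}{\mu_H}\,b_t(K_2)+\frac1{8|\mathcal T|}.
\]
For this $t$ we have $\Phi_Hb_t(H)^2\gtrsim1$, so the property is not noise sensitive. On the other hand $b_t(H)^2\lesssim1/\mu_H$ by \eqref{eq:graph}, and thus $n^2p\,b_t(K_2)^2\lesssim\mu_H/(n^2p)\to0$.
\end{proof}

\subsection{Proofs for growing subgraphs}

\begin{proof}[Proof of Proposition \ref{prop:LS}(i)]
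Write $\Gamma=\Gamma_n$, $\ell=\ell_n$ and $v=v_\Gamma\le2\ell$. Note that $\ell^\ell=n^{o(1)}$.

Fix $H$. If $G\notin\PP_n$ and $G\cup H\in\PP_n$, take a minimal $J\subseteq H$ with $G\cup J\in\PP_n$. It has no edge in common with $G$, and deleting any of its edges from $G\cup J$ destroys the property. A graph containing $\Gamma$ has at most $\ell$ edges whose deletion destroys the property. Averaging over the copies of $J$ shows that, given $J\subseteq G$, all edges of $J$ are of this kind with probability $O(\ell^{e_J}/\mu_J)$. Therefore $b(H)\lesssim\ell^{e_H}/\Phi_H$.

Suppose that $\Phi_Hb(H)^2\gtrsim1$ along a subsequence. By Theorem \ref{thm:graphs} it suffices to reach a contradiction. By \eqref{eq:graph}, $\p(G\in\PP_n)$ is bounded away from $0$ and $1$. Also $1\lesssim\Phi_H\lesssim\ell^{2e_H}$. Passing to a further subsequence, we may assume that $\Phi_H=\mu_J$ for a fixed $J$. Then $p=\omega n^{-\alpha}$ with $\alpha=v_J/e_J$ and $|\log\omega|\lesssim\log\ell$. Hence, uniformly over subgraphs $\Gamma'\subseteq\Gamma$ with at least one edge,
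\[
\mu_{\Gamma'}=n^{\Delta(\Gamma')+o(1)},\qquad\text{where }\Delta(\Gamma')=v_{\Gamma'}-\alpha e_{\Gamma'}\in e_J^{-1}\mathbb Z.
\]
We may also assume that the sign of $\Delta(\Gamma)$ does not depend on $n$.

If $\Delta(\Gamma)<0$, then $\p(G\in\PP_n)\le\mu_\Gamma\to0$, a contradiction. If $\Delta(\Gamma)\ge0$, strict balance gives $\Delta(\Gamma')\ge1/e_J$ for all proper $\Gamma'$. Two cases remain.

Let $\Delta(\Gamma)>0$, and let $N$ count the embeddings of $\Gamma$ into $G$. Classifying pairs of embeddings by their common edges, we get
\[
\frac{\Var N}{(\E N)^2}\le(1+o(1))\,2^\ell v^v\max_{\Gamma'\subseteq\Gamma}\mu_{\Gamma'}^{-1}\to0.
\]
Thus $\p(G\in\PP_n)\to1$, again a contradiction.

Let $\Delta(\Gamma)=0$. We bound $b(H)$ by the expected number of embeddings of $\Gamma$ into $G\cup H$ which use an edge of $H$. The part $\Gamma'$ mapped into $H$ is a proper subgraph, because $\ell\to\infty$. Hence $b(H)\le n^{o(1)}\max_{\Gamma'\subsetneq\Gamma}\mu_\Gamma/\mu_{\Gamma'}\le n^{-1/e_J+o(1)}$. Since $\Phi_H=n^{o(1)}$, this contradicts $\Phi_Hb(H)^2\gtrsim1$.
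\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:LS}(ii)]
As in the example of \cite{LS}, we make the appearance of $\Gamma_n$ depend on that of a fixed subgraph. Here many copies of this subgraph will be required.

Let $t=\lceil3\log n/\log\log n\rceil$. Take $t$ disjoint copies of $K_5$, with one vertex $z_i$ chosen in each, and a path $u_2,\ldots,u_{t-1}$ on new vertices. Add the edges $u_iz_i$ for $2\le i\le t-1$, as well as $u_2z_1$ and $u_{t-1}z_t$. The resulting graph $\Gamma$ has $v=6t-2$ vertices and $2v+1$ edges.

In any subgraph, $k\ge1$ vertices of one clique span at most $2k$ edges, with equality only for the whole clique. A maximal run of $k$ consecutive path vertices is incident with at most $2k-1$ edges, plus one for each of $u_2,u_{t-1}$ that it contains. Hence every proper subgraph has at most twice as many edges as vertices, and $\Gamma$ is strictly balanced.

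Let $X$ count the copies of $K_5$ in $G$, and choose $p$ so that $\E X=t-\sqrt t$. Then $\omega:=np^2\sim(120t)^{1/5}\to\infty$. Put $s=\lceil\sqrt t\rceil$ and $m=t+4s-4$. The expected number of pairs of distinct copies of $K_5$ with a common vertex is $n^{-1+o(1)}$, and $\Var X\sim t$. Since $np^2\to\infty$ and $p\to0$, $X$ is asymptotically normal \cite{Ru}. So $G$ contains $m$ vertex-disjoint copies of $K_5$ with probability bounded away from zero.

We claim that, given that $m$ fixed disjoint $5$-sets are cliques, $G$ fails to contain $\Gamma$ with probability at most $e^{-ct\omega}$, where $c>0$ is a constant. Choose one \emph{root} in each clique. Name $t-4$ of the roots $z_3,\ldots,z_{t-2}$, and split the others into sets $A,A',B,B'$ of size $s$. We define disjoint layers of vertices outside the cliques, according to their neighbours among the roots:
\begin{itemize}
\item for $3\le i\le t-2$, $L_i$ consists of the vertices whose only such neighbour is $z_i$;
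\item $L_2$ consists of the vertices with exactly two such neighbours, one in $A$ and one in $A'$;
\item $L_{t-1}$ is defined like $L_2$, with $B,B'$ in place of $A,A'$.
\end{itemize}
Their sizes are binomial. By Chernoff's inequality, outside an event of probability $te^{-c't\omega}$, the inner layers have at least $np/2$ vertices and the two outer ones at least $t\omega/2$. The edges between layers have not been examined yet.

Let $R_2=L_2$, and let $R_{i+1}$ be the set of neighbours of $R_i$ in $L_{i+1}$. Put $k_2=t$ and $k_{i+1}=\min(k_i\omega/8,1/p)$. If $i\le t-3$ and $|R_i|\ge k_i$, then $|R_{i+1}|$ is conditionally binomial with mean at least $k_i\omega/4$. So $|R_{i+1}|\ge k_{i+1}$ except with probability $e^{-t\omega/32}$. Since $(\omega/8)^{t-4}=n^{3/5+o(1)}\ge1/p$, we have $k_{t-2}=1/p$. Given $|R_{t-2}|\ge1/p$, the set $R_{t-1}$ is empty with probability at most $e^{-t\omega/2}$. A path through all the layers yields a copy of $\Gamma$, which proves the claim.

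By the union bound, the probability that $G$ contains $m$ disjoint copies of $K_5$ but no copy of $\Gamma$ is at most $e^{-ct\omega}(\E X)^m/m!\le e^{t-ct\omega}\to0$. Hence $\E F\gtrsim1$, where $F$ is the indicator of containing $\Gamma$. Since $F=1$ forces $X\ge t$,
\[
\Cov(F,X)=\E[F\,(X-\E X)]\ge\sqrt t\;\E F\gtrsim\sqrt{\Var X}.
\]
As $X$ is a polynomial of degree $10$ in the edge indicators, the Fourier weight of $F$ of orders $1,\ldots,10$ does not tend to zero.
\end{proof}

\appendix

\section{Polynomials in independent random variables}

The following lemma is a variant of the hypercontractive inequalities of \cite{KLLM,KLM}, and we prove it by their replacement method.

\begin{lemma}\label{le:poly}
Let $q\ge2$ be even, and let $\xi_1,\ldots,\xi_N$ be independent and centered, with $|\E\xi_i^k|\le2s_i$ for $2\le k\le q$. Let $Q(x)=\sum_{|S|=m}c_S\prod_{i\in S}x_i$ and $s^U=\prod_{i\in U}s_i$, all index sets being subsets of $[N]$. Then
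\[
\E Q(\xi)^q\le(4q)^{qm/2}\sum_{|U|\le m}s^Uq^{q|U|/2}\Big(\sum_{S\supseteq U}s^{S\setminus U}c_S^2\Big)^{q/2}.
\]
\end{lemma}

\begin{proof}
Let $\zeta_i$ be independent symmetric variables with values $\pm\sqrt{s_i}$, independent of $\xi$. We claim that for all real $u,w$,
\begin{equation}\label{eq:one}
\E(u+w\xi_i/2)^q\le\E(u+w\zeta_i)^q+s_i(qw)^q.
\end{equation}
The left-hand side is at most $u^q+2s_i\Sigma$, where $\Sigma=\sum_{k=2}^q\binom qk|u|^{q-k}|w/2|^k$. If $q|w|\le|u|$, the bound $\binom qk\le\binom q2q^{k-2}/(k-2)!$ gives $2\Sigma\le\frac{\sqrt e}2\binom q2u^{q-2}w^2$. If $q|w|>|u|$, the bound $\binom qk\le q^k/k!$ gives $2\Sigma\le(qw)^q$. Since $\E(u+w\zeta_i)^q\ge u^q+\binom q2s_iu^{q-2}w^2$, \eqref{eq:one} holds in both cases.

The polynomial $Q$ and its partial derivatives $\partial_UQ$ are affine in each variable. Applying \eqref{eq:one} conditionally to one variable after another, we obtain
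\[
2^{-qm}\E Q(\xi)^q=\E Q(\xi/2)^q\le\sum_{|U|\le m}s^Uq^{q|U|}\,\E(\partial_UQ(\zeta))^q.
\]
Bonami's inequality \cite[Chapter 9]{OD} states that $\|h\|_q\le(q-1)^{k/2}\|h\|_2$ for a polynomial $h$ of degree $k$ in independent symmetric signs. We apply it to $\partial_UQ(\zeta)$, which has degree $m-|U|$ and second moment $\sum_{S\supseteq U}s^{S\setminus U}c_S^2$.
\end{proof}

\section{Reduction of product spaces to the Poisson case (Corollary \ref{cor:product})}\label{app:product}

Let $\nu_i$ be the law of $X_i$ on a space $\Omega_i$, and fix functions $\beta_U$ satisfying \eqref{eq:product-majorant}. Only finitely many functions are involved, so we may assume that the $\sigma$-fields are countably generated. Let $\XX$ be the disjoint union of the spaces $\Omega_i\times[0,\infty)$, each carrying the product of $\nu_i$ and Lebesgue measure. We regard the second coordinate as time. Realize $X_i$ as the first coordinate of the earliest point of $\eta$ in the $i$-th component, and put $F=f(X)$. The earliest times are independent standard exponential variables, independent of $X$.

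Call a configuration \emph{simple} if it has at most one point in each component. We write it as $(y_i,t_i)_{i\in U}$ with $U\subseteq[n]$, and put $t_U=\sum_{i\in U}t_i$. Adding the point $(y_i,t_i)$ changes the law of $X_i$ to $\nu_i+e^{-t_i}(\delta_{y_i}-\nu_i)$. Hence $\widehat F=e^{-t_U}f_U(y_U)$ on simple configurations. Integrating out the times gives $W_d(F)\ge2^{-d}W_d(f)$.

When an arbitrary configuration $S$ with $|S|\le d$ is added, those of its points which become earliest in their components form a simple configuration, independent of $X$. It contains a given simple subconfiguration $(y_i,t_i)_{i\in U}$ of $S$ with probability at most $e^{-t_U}$. By \eqref{eq:product-majorant}, the function equal to $e^{-t_U}\beta_U(y_U)$ on simple configurations, and to zero on the others, is therefore a $d$-majorant of $F$. Its squared norm is at most $\sum_U\E\beta_U(X_U)^2$. Theorem \ref{thm:level} now gives \eqref{eq:level-q} for $f$ with the constant $2^{9d}$. The other two inequalities follow from it exactly as in Section \ref{sec:proofs}.

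Finally, let the $X_i$ be real and let $f$ be nondecreasing. With coordinatewise maxima and minima, the left-hand side of \eqref{eq:product-majorant} is at most
\[
\E f(y_S\vee X_S,X_{S^c})-\E f(y_S\wedge X_S,X_{S^c})=\sum_{\emptyset\ne U\subseteq S}\big(\E f_U(y_U\vee X_U)-\E f_U(y_U\wedge X_U)\big)
\]
for almost all $y_S$. Let $\beta_U(y_U)$ be the absolute value of the summand corresponding to $U$. The maximum and the minimum of two independent copies of $X_i$ have densities at most $2$ with respect to $\nu_i$. By Jensen's inequality, $\E\beta_U(X_U)^2\le2^{|U|+2}\E f_U^2$, which gives the asserted bound on $\II_d(f)$. \qed

\end{document}
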